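\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Star}{\mathcal S_{2n}}
\newcommand{\M}{\mathcal M}
\newcommand{\into}{\hookrightarrow}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Mas}{Mas}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Rank of the coarse symplectic Banach--Mazur distance]
{Large-scale rank of the coarse symplectic Banach--Mazur distance in every dimension}
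\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq2$, we consider star-shaped domains in $\R^{2n}$ with the coarse symplectic Banach--Mazur distance. We prove that this space contains an isometric copy of $(\R^d,\|\cdot\|_\infty)$ for every $d$. Its rank and asymptotic dimension are therefore infinite, and it contains every finite metric space isometrically. Infinite rank was known for $n=2$ by means of embedded contact homology, which is not available in higher dimensions. We deduce that no finite list of symplectic capacities decides the embedding problem for star-shaped domains, even up to a constant factor, whereas two suffice for convex domains. Our flats consist of explicit toric domains, and we determine exactly which of them embed in one another.
\end{abstract}
\maketitle

\section{Introduction}

One way to gauge the size of a metric space is to ask which Euclidean spaces it contains quasi-isometrically. The largest possible dimension is its \emph{rank}, an invariant that goes back to Gromov~\cite{Gro93}. For a space of symplectic domains, rank has a concrete meaning. It bounds from below the number of capacities needed to decide, up to a constant factor, whether one domain embeds symplectically in another. For star-shaped domains the rank is known to be infinite in dimension four. To our knowledge, the problem has remained open in all higher dimensions, where symplectic embeddings are much more flexible. We settle it here. Table~\ref{table} compares our result with earlier ones.

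\begin{table}[h]
\centering\small
\begin{tabular}{llcll}
\toprule
\textbf{Domains in $\R^{2n}$} & \textbf{Distance} & \textbf{Range} & \textbf{Rank} & \textbf{References}\\
\midrule
Convex & coarse & $n\geq2$ & $2$ & follows from \cite{Gut08}\\
Star-shaped & fine & $n\geq2$ & $\infty$ & \cite{Ush22}\\
Star-shaped & coarse & $n=2$ & $\infty$ & \cite{CGH23}\\
\midrule
\textbf{Star-shaped} & \textbf{coarse} & $n\geq2$ & $\infty$, \textbf{with isometric flats} & Thm.~\ref{thm:main}\\
\bottomrule
\end{tabular}
\medskip
\caption{Rank for the symplectic Banach--Mazur distances.}
\label{table}
\end{table}

We write $\Star$ for the set of bounded open star-shaped domains in $\R^{2n}=\CC^n$ whose boundary is smooth and transverse to the radial direction. The notation $X\into Y$ means that $X$ embeds symplectically in $Y$. For $\rho>0$ we put $\rho X=\{\sqrt\rho\,z: z\in X\}$, so that areas are multiplied by $\rho$. The \emph{coarse symplectic Banach--Mazur distance} is the pseudometric
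\[
d_c(X,Y)=\log\max\{\Dil(X,Y),\Dil(Y,X)\},\qquad
\Dil(X,Y)=\inf\{\rho: X\into\rho Y\}.
\]

\subsection{Rank for the symplectic Banach--Mazur distances}

Distances of this kind were proposed by Ostrover and Polterovich; see~\cite{PRSZ20}. Besides $d_c$ there are larger, \emph{fine} distances, whose definitions impose an unknottedness condition on the embeddings. That condition makes the barcode of symplectic homology stable. In this way Stojisavljevi\'c--Zhang~\cite{SZ21} found quasi-flats of every dimension among domains in cotangent bundles of surfaces of positive genus, and Usher~\cite{Ush22} found them in $\Star$.

These arguments do not apply to $d_c$. Indeed, Usher also constructed sequences that converge for the coarse distance and go to infinity for the fine one. The rank of $d_c$ was determined for $n=2$ by Cristofaro-Gardiner--Hind~\cite{CGH23}, who constructed quasi-flats of every dimension consisting of dynamically convex domains. Theirs is the closest earlier result. Their obstructions are the ECH capacities, which are defined only in dimension four.

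For convex domains the rank is small in every dimension. By John's theorem and Guth's embeddings of polydisks~\cite{Gut08}, a convex domain is determined up to bounded distance by its Gromov width and its volume.

\subsection{From geodesic currents to toric domains}

Our plan comes from a different subject. Mart\'inez-Granado and Sapir~\cite{MGS26} prove that projective filling geodesic currents have infinite geometric rank in the Lipschitz metric, which, like $d_c$, is built from two dilatations. They add $d$ weighted curves of the form $a^Nb$ to a fixed filling current, choosing them so that their normalized intersection matrix is nearly diagonal. Intersecting with the $k$-th curve then reads off the $k$-th weight, and the weights become $\ell^\infty$ coordinates.

Here the fixed current becomes a small neighborhood of the origin. The curves become thin spikes around cones over Lagrangian tori, and the weights become the lengths of the spikes. The spikes are tested against loops of unitary matrices with large winding number. In~\cite{MGS26} the matrix of tests is made nearly diagonal by separating scales. Ours is made exactly diagonal by the Chinese remainder theorem.

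The symplectic tools have their own history. Testing domains with Lagrangian tori is the idea of the shape invariant of Sikorav and Eliashberg~\cite{Eli91}. It was developed in dimension four by Hind--Opshtein~\cite{HO20} and Hind--Zhang~\cite{HZ24}, and we understand that Hind and Zhang have also applied it to $d_c$ in that dimension. Chekanov~\cite{Che96} used the relation between area and Maslov classes to classify product tori, and toric domains with a thin spike appear in work of Hermann~\cite{Her98}. We use Lagrangian suspension as in Polterovich~\cite{Pol93} (see also~\cite{AS01}), and the lifting step of symplectic folding~\cite{LM95}. Our contribution is a way of combining these that detects one spike and ignores all the others.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every $n\geq2$ and $d\geq1$ there is an isometric embedding
\[
(\R^d,\|\cdot\|_\infty)\longrightarrow(\Star,d_c).
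\]
\end{theorem}

The hypothesis on $n$ is necessary, since for $n=1$ area is the only invariant.

\begin{cor}\label{cor:rank}
Let $n\geq2$. The space $(\Star,d_c)$ has infinite rank and infinite asymptotic dimension. It contains every finite metric space isometrically, and it does not embed coarsely in Hilbert space. It is not quasi-isometric to its subspace of convex domains.
\end{cor}

Theorem~\ref{thm:main} follows from the complete solution of an embedding problem. A domain is \emph{toric} if it is invariant under rotation of each complex coordinate.

\begin{theorem}\label{thm:family}
Let $n\geq2$ and $d\geq1$. There are toric domains $X(t)\in\Star$, for $t\in(0,\infty)^d$, such that $X(\rho t)=\rho X(t)$ and the following are equivalent:
\begin{enumerate}
\item $t_k\leq t'_k$ for $k=1,\dots,d$;
\item $X(t)\subset X(t')$;
\item $X(t)\into X(t')$.
\end{enumerate}
\end{theorem}

Since the optimal embeddings are inclusions, the same flats are isometric for every pseudometric that lies between $d_c$ and its analog defined by inclusions. With compatible normalizations, this covers the fine distances.

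By a \emph{capacity} we mean a function $c\colon\Star\to(0,\infty)$ such that $c(\rho X)=\rho\,c(X)$, and $c(X)\leq c(Y)$ whenever $X\into Y$. The Gromov width, the Ekeland--Hofer capacities and the $n$-th root of the volume are examples.

\begin{cor}\label{cor:capacities}
Let $n\geq2$, let $c_1,\dots,c_q$ be any capacities, and let $\rho>1$. There are $X,Y\in\Star$ with $c_i(X)=c_i(Y)$ for all $i$, such that $X\not\into\rho Y$ and $Y\not\into\rho X$.
\end{cor}

Cristofaro-Gardiner and Hind also treat open subsets of complete exact symplectic $4$-manifolds. In that setting $\rho U$ is the image of $U$ under the Liouville flow at time $\log\rho$, and $d_c$ is defined by the same formula. This result, too, extends to all higher dimensions.

\begin{cor}\label{cor:exact}
Let $W$ be an exact symplectic manifold of dimension $2n\geq4$ with complete Liouville flow. For every $d$, the space of open subsets of $W$ with the distance $d_c$ contains an isometric copy of $(\R^d,\|\cdot\|_\infty)$.
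\end{cor}

\subsection{Further questions}

\paragraph{\textbf{Dynamical convexity}}
The quasi-flats of~\cite{CGH23} consist of dynamically convex domains. We make no such claim for ours.

\begin{question}
Is the rank of the dynamically convex domains in $(\Star,d_c)$ infinite for $n\geq3$?
\end{question}

\paragraph{\textbf{Flats of infinite dimension}}
Our families for different values of $d$ are not nested, because the construction solves $d$ congruences simultaneously.

\begin{question}
Does every separable metric space embed quasi-isometrically in $(\Star,d_c)$?
\end{question}

\subsection*{Organization}
Section~\ref{sec:background} fixes conventions. Section~\ref{sec:tori} introduces the capacities that will serve as coordinates, and Section~\ref{sec:outline} sketches the proof of Theorem~\ref{thm:family}. That proof occupies Sections~\ref{sec:loops} and~\ref{sec:domains}. Theorem~\ref{thm:main} and the corollaries are deduced in Section~\ref{sec:rank}. The one lemma that requires holomorphic curves is proved in the Appendix.

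\section{Background}\label{sec:background}

\subsection{Star-shaped and toric domains}

On $\CC^n$ we use $\omega=\sum dx_j\wedge dy_j$ and its primitive $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$, so that $\lambda_z(w)=\frac12\omega(z,w)$. We write $S^1=\R/\Z$, and $D(a)\subset\CC$ for the open disk of area $a$ centered at $0$. The \textbf{moment map} is
\[
\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2).
\]
In the coordinates $z_j=\sqrt{\mu_j/\pi}\,e^{2\pi i\theta_j}$ we have $\lambda=\sum\mu_j\,d\theta_j$.

The elements of $\Star$ are the sets $X=\{F<1\}$, where $F$ is homogeneous of degree two and is smooth and positive away from $0$. Then $\rho X=\{F<\rho\}$. If $F$ factors through $\mu$, then $X$ is toric.

\subsection{Area and Maslov classes}

All Lagrangian tori are embedded. A Lagrangian torus $L\subset\CC^n$ has an \textbf{area class} and a \textbf{Maslov class},
\[
\alpha_L\colon H_1(L;\Z)\to\R,\qquad \Mas_L\colon H_1(L;\Z)\to2\Z.
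\]
The first is given by integrating any primitive of $\omega$ on $\CC^n$. The second is the Maslov index of the loop of tangent planes. It equals $2$ on a positively oriented circle in $\CC$, and it is even because $L$ is orientable.

The \textbf{index} of a loop of symplectic matrices is given by the isomorphism $\ind\colon\pi_1(Sp(2n))\cong\pi_1(U(n))\to\Z$. On a unitary loop it is the degree of the determinant. For a loop $\Psi$ of symplectic matrices and a loop $\ell$ of Lagrangian planes,
\begin{equation}\label{eq:maslov}
\Mas(\Psi\ell)=\Mas(\ell)+2\ind(\Psi);
\end{equation}
see~\cite[Chapter~2]{MS17}.

\subsection{Rank and asymptotic dimension}

The \textbf{rank} of a pseudometric space is the supremum of those $d$ for which $\R^d$ embeds in it quasi-isometrically. It is at most the flat rank and the geometric rank of~\cite{MGS26}, so infinite rank in our sense implies that both of those are infinite. About asymptotic dimension we need only that it equals $d$ for $\R^d$ and is monotone under quasi-isometric embeddings~\cite{BD08}.

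\section{Lagrangian tori of type \texorpdfstring{$(b,p)$}{(b,p)}}\label{sec:tori}

\begin{defi}
Let $b>0$ and let $p$ be an odd prime. A Lagrangian torus $L\subset\CC^N$ has \textbf{type $(b,p)$} if, for every $\beta\in H_1(L;\Z)$,
\[
\alpha_L(\beta)/b\in\Z\qquad\text{and}\qquad \alpha_L(\beta)/b\equiv\Mas_L(\beta)\pmod p.
\]
\end{defi}

It suffices to check this on a basis of $H_1(L;\Z)$.

\begin{example}\label{ex:product}
An embedded circle in $\CC$ enclosing area $2b$ or $(2+p)b$ has type $(b,p)$. A product of tori of type $(b,p)$ has type $(b,p)$. In particular, if $v=(2,2+p,2,\dots,2)\in\R^n$, then $\mu^{-1}(bv)$ has type $(b,p)$.
\end{example}

\begin{lem}\label{lem:invariance}
Let $U\subset\CC^N$ be open and simply connected, and let $\phi\colon U\to\CC^N$ be a symplectic embedding. If $L\subset U$ has type $(b,p)$, then so does $\phi(L)$.
\end{lem}

\begin{proof}
The closed form $\phi^*\lambda-\lambda$ is exact, so $\phi$ preserves the area class. Every loop in $L$ contracts in $U$, so $D\phi$ has index zero along it. By~\eqref{eq:maslov}, $\phi$ preserves the Maslov class.
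\end{proof}

\begin{prop}\label{prop:cylinder}
If $p>N$, then $\CC^{N-1}\times D(2b)$ contains no Lagrangian torus of type $(b,p)$.
\end{prop}

\begin{proof}
Suppose that $\Lambda$ is such a torus. Lemma~\ref{lem:disk} gives a class $\beta$ with $\alpha_\Lambda(\beta)=b$ and $3-N\leq\Mas_\Lambda(\beta)\leq N+1$. The integer $\Mas_\Lambda(\beta)-1$ is then divisible by $p$ and has absolute value at most $N$. Hence $\Mas_\Lambda(\beta)=1$, which is impossible because the Maslov class is even.
\end{proof}

For $X\in\Star$ and an odd prime $p>n$, define
\[
\kappa_p(X)=\sup\{b: X\text{ contains a Lagrangian torus of type }(b,p)\}.
\]

\begin{lem}\label{lem:capacity}
The function $\kappa_p$ is a capacity.
\end{lem}

\begin{proof}
It is positive by Example~\ref{ex:product}, finite by Proposition~\ref{prop:cylinder}, and monotone by Lemma~\ref{lem:invariance}. Multiplication by $\sqrt\rho$ turns type $(b,p)$ into type $(\rho b,p)$, which gives homogeneity.
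\end{proof}

\section{Introduction to Theorem~\ref{thm:family}}\label{sec:outline}

\subsection{Idea of proof}

We take distinct primes $p_1,\dots,p_d$ and build $X(t)$ so that $\kappa_{p_k}(X(t))=t_k$ for each $k$. For $u\in\Z^n$, let
\[
R_u(\theta)=\diag(e^{2\pi iu_1\theta},\dots,e^{2\pi iu_n\theta}),\qquad\theta\in S^1.
\]
This loop has index $u_1+\dots+u_n$ and Hamiltonian $\langle u,\mu\rangle$.

\begin{enumerate}
\item The moment image of $X(t)$ has a thin spike along the segment from $0$ to $t_jv_j$, where $v_j=(2,2+p_j,2,\dots,2)$. Example~\ref{ex:product} gives $\kappa_{p_k}(X(t))\geq t_k$.
\item A torus of type $(b,p)$ cannot lie in the region where the Hamiltonian of a loop of index $m$ has absolute value less than $b$, if $2m\equiv-1\pmod p$. Otherwise its suspension would violate Proposition~\ref{prop:cylinder}.
\item After adding one complex dimension, we may use different loops on different spikes, provided that they all have the same index.
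\item For each $k$ we choose loops of a common index $m_k$, with $2m_k\equiv-1\pmod{p_k}$. On the $k$-th spike the Hamiltonian is bounded by $t_k$. Along the core of every other spike it vanishes, however long that spike is. This gives $\kappa_{p_k}(X(t))\leq t_k$.
\end{enumerate}

\subsection{Example of a diagonal family of tests}

Let $n=d=2$, $p_1=5$ and $p_2=7$, so that $v_1=(2,7)$ and $v_2=(2,9)$. For the first test we use $u=(10,-3)$ on the first spike and $u=(9,-2)$ on the second. Both loops have index $7$, and the pairings with $v_1$ and $v_2$ are $-1$ and $0$, respectively. For the second test we use $(14,-4)$ and $(13,-3)$. Both loops have index $10$, and the pairings are $0$ and $-1$.

\section{Upper bounds from loops of unitary matrices}\label{sec:loops}

Write $\CC^{n+1}=\CC^n\times\R^2$, with coordinates $(z,x,y)$. A \textbf{family of loops} is a smooth map $A\colon\R\times S^1\to U(n)$. The loops $A(x,\cdot)$ all have the same index, which we call the index of $A$. Define
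\[
H_A(z,x,\theta)=\tfrac12\,\omega\bigl(Az,(\partial_\theta A)z\bigr),\qquad
Q_A(z,x,\theta)=\tfrac12\,\omega\bigl(Az,(\partial_xA)z\bigr).
\]
Both are quadratic forms in $z$. Since unitary matrices preserve $\lambda$, the pullback of $\lambda$ by $(z,x,\theta)\mapsto A(x,\theta)z$ is
\begin{equation}\label{eq:pullback}
\lambda+Q_A\,dx+H_A\,d\theta.
\end{equation}
Moreover,
\begin{equation}\label{eq:diagonal}
A(x,\cdot)=R_u\quad\Longrightarrow\quad H_A(z,x,\theta)=\langle u,\mu(z)\rangle.
\end{equation}

\subsection{Suspension}

\begin{lem}\label{lem:suspension}
Let $p>n+2$ be prime, and let $A$ be a family of loops whose index $m$ satisfies $2m\equiv-1\pmod p$. If $L'\subset\CC^{n+1}$ is a Lagrangian torus of type $(b,p)$, then $|H_A(z,x,\theta)|\geq b$ for some $(z,x,y)\in L'$ and $\theta\in S^1$.
\end{lem}

\begin{proof}
Suppose that $|H_A|<b$ on $L'\times S^1$. Let $P=\CC^{n+1}\times\R\times S^1$, with coordinates $(z,x,y,r,\theta)$ and symplectic form $d\nu$, where
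\[
\nu=\lambda-y\,dx+r\,d\theta.
\]
The map
\[
E(z,x,y,r,\theta)=\bigl(A(x,\theta)z,\ x,\ y+Q_A(z,x,\theta),\ r-H_A(z,x,\theta),\ \theta\bigr)
\]
is a diffeomorphism of $P$, and $E^*\nu=\nu$ by~\eqref{eq:pullback}. The map
\[
\Pi(z,x,y,r,\theta)=\bigl(z,x,y,\sqrt{r/\pi}\,e^{2\pi i\theta}\bigr)
\]
embeds $\{0<r<2b\}$ in $\CC^{n+1}\times D(2b)$, and it pulls back a primitive of the standard symplectic form on $\CC^{n+2}$ to $\nu$.

The torus $\Lambda_0=L'\times\{b\}\times S^1$ is Lagrangian in $P$, and by our assumption $E(\Lambda_0)\subset\{0<r<2b\}$. Thus
\[
\Lambda=\Pi(E(\Lambda_0))\subset\CC^{n+1}\times D(2b)
\]
is a Lagrangian torus. Identify its first homology with $H_1(L';\Z)\oplus\Z\sigma$, where $\sigma$ is the class of the $S^1$ factor. Integrating $\nu$ over loops in $\Lambda_0$ gives
\begin{equation}\label{eq:area}
\alpha_\Lambda(\beta+l\sigma)=\alpha_{L'}(\beta)+lb.
\end{equation}

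To compute the Maslov class, trivialize $TP$ by the coordinates. Along a loop of class $\beta+l\sigma$, the tangent planes of $\Lambda_0$ have Maslov index $\Mas_{L'}(\beta)$. The derivative $DE$ is defined on all of $P$, which deformation retracts to the circle $\{z=0,\ x=y=r=0\}$. Since $Q_A$ and $H_A$ are quadratic in $z$, on this circle $DE=A(0,\theta)\oplus\mathrm{Id}$. Hence $DE$ has index $lm$ along our loop. On the $(r,\theta)$-plane, $D\Pi$ is a positive diagonal matrix followed by rotation through $2\pi\theta$, and on the other coordinates it is the identity. Hence it has index $l$ along the image of our loop. By~\eqref{eq:maslov},
\begin{equation}\label{eq:index}
\Mas_\Lambda(\beta+l\sigma)=\Mas_{L'}(\beta)+l(2m+2).
\end{equation}

Since $2m+2\equiv1\pmod p$, equations~\eqref{eq:area} and~\eqref{eq:index} show that $\Lambda$ has type $(b,p)$. This contradicts Proposition~\ref{prop:cylinder} with $N=n+2$.
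\end{proof}

\subsection{Lifting}

We now tie the parameter $x$ to the moment map, so that the loop can vary from one part of a toric domain to another.

\begin{prop}\label{prop:test}
Let $p$ and $A$ be as in Lemma~\ref{lem:suspension}, and let $f\colon\R^n\to\R$ be smooth. If $L\subset\CC^n$ is a Lagrangian torus of type $(b,p)$, then there is a point $(z,x,\theta)\in\CC^n\times\R\times S^1$ with
\[
\mu(z)\in\mu(L),\qquad |x-f(\mu(z))|<1,\qquad |H_A(z,x,\theta)|\geq b.
\]
\end{prop}

\begin{proof}
Define a diffeomorphism $S$ of $\CC^{n+1}$ by
\[
S(z,x,y)=\bigl(z',\ x+f(\mu(z)),\ y\bigr),\qquad
z'_j=e^{-2\pi i\,y\,\partial_jf(\mu(z))}z_j.
\]
It preserves $\mu$. On the dense set where all $z_j\neq0$, it replaces $\theta_j$ by $\theta_j-y\,\partial_jf$. There it changes the symplectic form $\sum d\mu_j\wedge d\theta_j+dx\wedge dy$ by
\[
-df\wedge dy-y\sum_{j,l}\partial_j\partial_lf\;d\mu_j\wedge d\mu_l+df\wedge dy=0.
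\]
So $S$ is a symplectomorphism.

Let $\gamma$ be an embedded circle in the strip $\{|x|<1\}\subset\R^2$ enclosing area $2b$. By Example~\ref{ex:product} and Lemma~\ref{lem:invariance}, the torus $L'=S(L\times\gamma)$ has type $(b,p)$. Every $(z,x,y)\in L'$ satisfies $\mu(z)\in\mu(L)$ and $|x-f(\mu(z))|<1$. Now apply Lemma~\ref{lem:suspension}.
\end{proof}

\section{Toric domains with prescribed capacities}\label{sec:domains}

Fix $n\geq2$, $d\geq1$ and distinct primes $p_1,\dots,p_d>n+2$. Put
\[
v_j=(2,2+p_j,2,\dots,2)\in\R^n.
\]

\subsection{The tests}

\begin{lem}\label{lem:crt}
There are integers $m_k$ and vectors $u_{kj}\in\Z^n$, for $1\leq j,k\leq d$, such that
\[
2m_k\equiv-1\pmod{p_k},\qquad \ind(R_{u_{kj}})=m_k,\qquad \langle u_{kj},v_j\rangle=-\delta_{kj}.
\]
\end{lem}

\begin{proof}
The $p_j$ are distinct odd primes. By the Chinese remainder theorem there is $m_k$ such that $w_{kj}=(2m_k+\delta_{kj})/p_j$ is an integer for every $j$. Set
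\[
u_{kj}=(m_k+w_{kj},\,-w_{kj},\,0,\dots,0).
\]
Its entries add up to $m_k$, and $\langle u_{kj},v_j\rangle=2m_k-p_jw_{kj}=-\delta_{kj}$.
\end{proof}

For fixed $k$, the loops $R_{u_{k1}},\dots,R_{u_{kd}}$ have the same index, so they are homotopic in $U(n)$. Hence there is a family of loops $A_k$ of index $m_k$ such that
\begin{equation}\label{eq:Ak}
A_k(x,\cdot)=R_{u_{kj}}\qquad\text{for }|x-3j|\leq1,\quad j=1,\dots,d,
\end{equation}
and such that $A_k$ is independent of $x$ on each of the rays $x\leq3$ and $x\geq3d$. Write $H_k=H_{A_k}$. As $(x,\theta)$ varies, the quadratic forms $H_k(\cdot,x,\theta)$ range over a compact set. So there is $C>0$ with
\begin{equation}\label{eq:C}
|H_k(z,x,\theta)|\leq C\,|\mu(z)|\qquad\text{for all }k,z,x,\theta,
\end{equation}
where $|\cdot|$ is the Euclidean norm.

\subsection{The domains}

The vectors $v_j$ span distinct rays, and $\langle u_{jj},v_j\rangle=-1$. We can therefore choose pairwise disjoint cones $V_j$, closed in $\R^n\setminus\{0\}$, such that $V_j$ is a neighborhood of $v_j$ and $\langle u_{jj},\cdot\rangle<0$ on $V_j$. Choose smooth functions $\chi_j\colon\R^n\setminus\{0\}\to[0,1]$, homogeneous of degree zero and supported in $V_j$, with $\chi_j(v_j)=1$. Put $\chi_0=1-\sum_{j=1}^d\chi_j\geq0$, and define
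\[
G_k(\xi)=\chi_0(\xi)\,C^2|\xi|^2+\sum_{j=1}^d\chi_j(\xi)\,\langle u_{kj},\xi\rangle^2,\qquad G_k(0)=0.
\]
Each $G_k$ is nonnegative, homogeneous of degree two, and smooth away from $0$. By Lemma~\ref{lem:crt},
\begin{equation}\label{eq:G}
G_k(v_j)=\delta_{kj}.
\end{equation}
For $t\in(0,\infty)^d$, set
\begin{equation}\label{eq:X}
F_t(z)=\Bigl(\sum_{k=1}^d\frac{G_k(\mu(z))}{t_k^2}\Bigr)^{1/2},\qquad X(t)=\{F_t<1\}.
\end{equation}

\begin{lem}\label{lem:domain}
The set $X(t)$ is a toric domain in $\Star$, and $X(\rho t)=\rho X(t)$.
\end{lem}

\begin{proof}
Let $\xi\neq0$. If $\chi_0(\xi)>0$, then every $G_k(\xi)$ is positive. Otherwise $\chi_j(\xi)=1$ for some $j\geq1$, and $G_j(\xi)=\langle u_{jj},\xi\rangle^2>0$. So $F_t$ is positive and smooth away from $0$. It is homogeneous of degree two in $z$, it factors through $\mu$, and $F_{\rho t}=F_t/\rho$.
\end{proof}

\begin{prop}\label{prop:compute}
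For all $t$ and $k$, we have $\kappa_{p_k}(X(t))=t_k$.
\end{prop}

\begin{proof}
The torus $\mu^{-1}(bv_k)$ has type $(b,p_k)$, and $F_t=b/t_k$ on it by~\eqref{eq:G}. It therefore lies in $X(t)$ whenever $b<t_k$. This gives $\kappa_{p_k}(X(t))\geq t_k$.

Conversely, let $L\subset X(t)$ be any Lagrangian torus of type $(b,p_k)$. The sets $V_j\cap\{|\xi|\geq t_k/C\}$ are pairwise disjoint and closed in $\R^n$. Choose a smooth function $f\colon\R^n\to\R$ that equals $3j$ on the $j$-th of them. Apply Proposition~\ref{prop:test} to $p_k$, $A_k$ and $f$. We obtain $(z,x,\theta)$ such that, writing $\xi=\mu(z)$ and $h=H_k(z,x,\theta)$,
\[
\xi\in\mu(X(t)),\qquad |x-f(\xi)|<1,\qquad |h|\geq b.
\]
It suffices to show that $|h|<t_k$.

If $|\xi|<t_k/C$, this follows from~\eqref{eq:C}. Suppose that $|\xi|\geq t_k/C$. For any $j\geq1$ with $\chi_j(\xi)>0$ we have $\xi\in V_j$, so $f(\xi)=3j$ and $|x-3j|<1$. Then $h=\langle u_{kj},\xi\rangle$ by~\eqref{eq:Ak} and~\eqref{eq:diagonal}. Using~\eqref{eq:C} for the term with $\chi_0$, we get
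\[
h^2=\chi_0(\xi)h^2+\sum_{j=1}^d\chi_j(\xi)h^2\leq G_k(\xi)<t_k^2.
\]
The last inequality holds by~\eqref{eq:X}, since $\xi\in\mu(X(t))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:family}}

\begin{proof}
By Lemma~\ref{lem:domain}, only the equivalence remains to be proved. If $t_k\leq t_k'$ for all $k$, then $F_{t'}\leq F_t$, so $X(t)\subset X(t')$. An inclusion is a symplectic embedding. Finally, if $X(t)\into X(t')$, then Lemma~\ref{lem:capacity} and Proposition~\ref{prop:compute} give, for every $k$,
\[
t_k=\kappa_{p_k}(X(t))\leq\kappa_{p_k}(X(t'))=t_k'.\qedhere
\]
\end{proof}

\section{The rank of \texorpdfstring{$(\Star,d_c)$}{the coarse distance} is infinite}\label{sec:rank}

For $a\in\R^d$, write $X_a=X(e^{a_1},\dots,e^{a_d})$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:family}, $X_a\into\rho X_{a'}$ if and only if $e^{a_k}\leq\rho e^{a_k'}$ for all $k$. Hence
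\begin{equation}\label{eq:dil}
\log\Dil(X_a,X_{a'})=\max_k\,(a_k-a_k'),
\end{equation}
and so $d_c(X_a,X_{a'})=\|a-a'\|_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Rank and asymptotic dimension are infinite by Theorem~\ref{thm:main}. A metric space with $d$ points embeds isometrically in $(\R^d,\|\cdot\|_\infty)$, by sending each point to its list of distances to all the points. A coarse embedding of $\Star$ in Hilbert space would thus give coarse embeddings of all finite metric spaces with the same control functions, and these do not exist~\cite{DGLY02}.

By John's theorem and the linear symplectic classification of ellipsoids, every convex domain is at uniformly bounded distance from a polydisk $D(s_1)\times\dots\times D(s_n)$ with $s_1\leq\dots\leq s_n$. By nonsqueezing~\cite{Gro85} and comparison of volumes, the distance between two polydisks is at least
\[
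\max\Bigl\{\Bigl|\log\frac{s_1}{s_1'}\Bigr|,\ \frac1n\Bigl|\log\frac{s_1\cdots s_n}{s_1'\cdots s_n'}\Bigr|\Bigr\}.
\]
Guth~\cite{Gut08} proved that there is a constant $C_n$ such that the first polydisk embeds in the second whenever $C_ns_1\leq s_1'$ and $C_ns_1\cdots s_n\leq s_1'\cdots s_n'$. So this bound is sharp up to an additive constant. The space of convex domains is therefore quasi-isometric to a half-plane, and has geometric rank and asymptotic dimension $2$. This is the value recorded in Table~\ref{table}.
\end{proof}

The next proof uses the Borsuk--Ulam theorem, which plays a similar part in the upper bounds on rank in~\cite{MGS26}.

\begin{proof}[Proof of Corollary~\ref{cor:capacities}]
Take $d=q+2$. Let $\Sigma$ be the Euclidean sphere of radius $R$ about $0$ in the hyperplane $\{\sum a_k=0\}$, so that $\dim\Sigma=q$. The logarithm of a capacity is $1$-Lipschitz for $d_c$. Hence
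\[
\Sigma\to\R^q,\qquad a\mapsto(c_1(X_a),\dots,c_q(X_a))
\]
is continuous, and it takes the same value at some pair $\pm a$. Since the entries of $a$ add up to zero, both $\max_ka_k$ and $\max_k(-a_k)$ are at least $\|a\|_\infty/d\geq Rd^{-3/2}$. For large $R$, equation~\eqref{eq:dil} shows that $\Dil(X_a,X_{-a})$ and $\Dil(X_{-a},X_a)$ both exceed $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Applying the Liouville flow to a Darboux ball shows that balls of every size embed symplectically in $W$. So each $X_a$ is symplectomorphic to an open set $U_a\subset W$. Then $\rho U_a$ is symplectomorphic to $\rho X_a$ for every $\rho$, and $d_c(U_a,U_{a'})=d_c(X_a,X_{a'})$.
\end{proof}

\section{Appendix}

The following lemma is of a well-known kind. The existence of a disk of small area is due to Gromov~\cite{Gro85}, Sikorav and Chekanov~\cite{Che98}. Bounds on the Maslov index go back to Viterbo~\cite{Vit90} and Polterovich~\cite{Pol91}; see also~\cite{CM18}. We derive the version we need by counting dimensions in Oh's proof~\cite{Oh97} of Chekanov's theorem.

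We use standard transversality and Gromov compactness~\cite{MS12,Fra08}. We also use Lazzarini's theorem~\cite{Laz11}: the relative homology class of a nonconstant $J$-holomorphic disk with boundary on an embedded Lagrangian is a sum of positive integer multiples of classes of simple $J$-holomorphic disks.

\begin{lem}\label{lem:disk}
Let $\Lambda\subset\CC^{N-1}\times D(2b)$ be a Lagrangian torus whose area class takes values in $b\Z$. Then there is $\beta\in H_1(\Lambda;\Z)$ with
\[
\alpha_\Lambda(\beta)=b\qquad\text{and}\qquad 3-N\leq\Mas_\Lambda(\beta)\leq N+1.
\]
\end{lem}

\begin{proof}
We identify $H_2(\CC^N,\Lambda;\Z)$ with $H_1(\Lambda;\Z)$ and drop the subscript $\Lambda$.

\smallskip\noindent\textbf{1. Setup.}
Being compact, $\Lambda$ lies in $\CC^{N-1}\times D(a)$ for some $a<2b$. The disk $D(a)$ has displacement energy $a$. So there is a compactly supported Hamiltonian $K\colon[0,1]\times\CC^N\to\R$ whose time-one map displaces $\Lambda$ and which satisfies
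\[
\|K\|=\int_0^1(\max K_\tau-\min K_\tau)\,d\tau<2b.
\]
Fix an open ball $B$ containing $\Lambda$ and the supports of all $K_\tau$. Choose a compatible almost complex structure $J$, standard outside $B$, for which all simple disks with boundary on $\Lambda$ are regular. A class represented by such a disk satisfies $N-3+\Mas\geq0$.

Every nonconstant $J$-holomorphic disk with boundary on $\Lambda$ has area at least $b$. By Lazzarini's theorem, a disk of area exactly $b$ therefore has the class of a simple disk. Thus
\begin{equation}\label{eq:lower}
\Mas\geq3-N\quad\text{for every $J$-holomorphic disk of area $b$.}
\end{equation}

\smallskip\noindent\textbf{2. The moduli spaces.}
Choose a smooth family of functions $\eta_R\colon\R\to[0,1]$, for $R\geq0$, each supported in $[-R-1,R+1]$, nondecreasing on $(-\infty,0]$ and nonincreasing on $[0,\infty)$. We require that $\eta_0=0$, and that $\eta_R=1$ on $[-R,R]$ when $R\geq1$. Put $K^R_{s,\tau}=\eta_R(s)K_\tau$, and consider solutions of
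\begin{equation}\label{eq:floer}
\partial_su+J\bigl(\partial_\tau u-X_{K^R_{s,\tau}}(u)\bigr)=0,\qquad
u\colon(\R\times[0,1],\R\times\{0,1\})\to(\CC^N,\Lambda),
\end{equation}
with finite energy $\mathcal E(u)=\int|\partial_su|^2$. By removal of singularities, $u$ extends to the closed disk obtained by adding the two ends of the strip. So it has a class $[u]$. By the maximum principle its image lies in $\overline B$. The usual energy identity gives $\mathcal E(u)\leq\alpha([u])+\|K\|$.

Since $K$ displaces $\Lambda$, there is $\delta>0$ such that $\int_0^1|\dot\gamma-X_{K_\tau}(\gamma)|^2\,d\tau\geq\delta$ for every path $\gamma$ with endpoints on $\Lambda$. Hence $\mathcal E(u)\geq2R\delta$ when $R\geq1$. Fix $R_0>\max\{1,b/\delta\}$. At $R=R_0$ there are then no solutions with $\alpha([u])\leq0$. At $R=0$ the solutions with $\alpha([u])\leq0$ are the constant maps, and these are regular.

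Now add to $K^R_{s,\tau}$ a small generic function of $(R,s,\tau,z)$ supported in $[0,R_0]\times[-1,1]\times[0,1]\times\overline B$ and vanishing at $R=0$ and $R=R_0$. Solutions still lie in $\overline B$, and they satisfy
\begin{equation}\label{eq:energy}
0\leq\mathcal E(u)\leq\alpha([u])+e
\end{equation}
for a constant $e<2b$. Let $\M(\beta)$ be the space of pairs $(R,u)$, where $R\in[0,R_0]$ and $u$ is a solution of the perturbed equation~\eqref{eq:floer} in class $\beta$. By transversality for Hamiltonian perturbations, whenever $\alpha(\beta)\leq0$ this space is a manifold with boundary, and
\begin{equation}\label{eq:dimension}
\dim\M(\beta)=N+1+\Mas(\beta).
\end{equation}

\smallskip\noindent\textbf{3. Bubbling.}
The boundary of $\M(0)$ is the copy of $\Lambda$ formed by the constant maps at $R=0$. Evaluation at the point $(0,0)$ of the strip is a map $\M(0)\to\Lambda$ that restricts to the identity on this boundary. Since $[\Lambda]\neq0$ in $H_N(\Lambda;\Z/2)$, the space $\M(0)$ is not compact.

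There are no nonconstant holomorphic spheres, because $\omega$ is exact. By~\eqref{eq:energy} and Gromov compactness, some sequence in $\M(0)$ converges to an element of some $\M(\beta_0)$ together with nonconstant $J$-holomorphic disks. Let their classes be $\beta_1,\dots,\beta_l$, so that $l\geq1$ and $\beta_0+\dots+\beta_l=0$. Applying~\eqref{eq:energy} to the element of $\M(\beta_0)$ gives
\[
\alpha(\beta_1)+\dots+\alpha(\beta_l)=-\alpha(\beta_0)\leq e<2b.
\]
Each term on the left is a positive multiple of $b$. So $l=1$ and $\alpha(\beta_1)=b$. By~\eqref{eq:lower}, $\Mas(\beta_1)\geq3-N$. Since $\M(-\beta_1)$ is nonempty, \eqref{eq:dimension} gives $\Mas(\beta_1)\leq N+1$.
\end{proof}

\end{document}
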